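\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath,enumitem,mathtools}
\usepackage[british]{babel}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}

\title[Resilience of spanning trees]{The Koml\'os--S\'ark\"ozy--Szemer\'edi theorem for sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the local resilience of sparse random graphs with respect to bounded degree spanning trees. Fix $\eps>0$ and $\Delta$, and let $p\ge(1+\eps)\log n/n$. We show that a.a.s., however one deletes at most a $(1/2-\eps)$-fraction of the edges at each vertex of $G_{n,p}$, what remains contains every $n$-vertex tree of maximum degree at most $\Delta$. The constant $1/2$ and the bound on $p$ are both asymptotically best possible.

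The same conclusion holds for random $d$-regular graphs with $d\ge(\log\log n)^{C}$, and for all $(n,d,\lambda)$-graphs with $d/\lambda\ge(\log\log n)^{C}$, where $C$ is an absolute constant.
\end{abstract}
\maketitle

\section{Introduction}

Dirac's theorem shows that minimum degree $n/2$ forces a Hamilton cycle in an $n$-vertex graph. Slightly larger minimum degree forces much more. Let $\cT(n,\Delta)$ be the family of $n$-vertex trees of maximum degree at most $\Delta$, and call a graph \emph{$\cT(n,\Delta)$-universal} if it contains all of them. Koml\'os, S\'ark\"ozy and Szemer\'edi~\cite{KSS} proved that, for fixed $\eps$ and $\Delta$ and large $n$, every $n$-vertex graph of minimum degree at least $(1/2+\eps)n$ is $\cT(n,\Delta)$-universal. We prove the analogue of this theorem inside sparse random and pseudorandom graphs.

\subsection{Spanning trees in random graphs}

Alon, Krivelevich and Sudakov~\cite{AKS} showed that a random graph of large constant average degree a.a.s.~contains all almost spanning trees of bounded degree. Spanning trees are considerably harder. Montgomery~\cite{Mon} confirmed a conjecture of Kahn by proving that $G_{n,p}$ is a.a.s.~$\cT(n,\Delta)$-universal for $p\ge C\log n/n$, where $C=C(\Delta)$, and he suggested that $C=1+o(1)$ should suffice. Cohen Antonir, Lichev and Zhukovskii~\cite{CLZ} recently removed the dependence of $C$ on $\Delta$.

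An \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices whose non-trivial eigenvalues have absolute value at most $\lambda$. Alon, Krivelevich and Sudakov~\cite{AKS} asked whether such a graph is $\cT(n,\Delta)$-universal once $d/\lambda$ is large in terms of $\Delta$. Hyde, Morrison, M\"uyesser and Pavez-Sign\'e~\cite{HMMP} proved universality when $d/\lambda\ge C(\Delta)\log^3n$.

\subsection{Local resilience}

We say that $G$ is \emph{$\alpha$-resiliently} $\cT(n,\Delta)$-universal if $G\setminus H$ is $\cT(n,\Delta)$-universal for every $H\subseteq G$ with $d_H(v)\le\alpha d_G(v)$ for all $v$. Questions of this kind were first studied systematically by Sudakov and Vu~\cite{SV}.

For Hamilton cycles, the constant $1/2$ of Dirac's theorem is known to survive in all the standard sparse settings. Lee and Sudakov~\cite{LS} proved this for $G_{n,p}$, and hitting time versions appear in~\cite{Mon2,NST}. Condon, Espuny D\'iaz, Gir\~ao, K\"uhn and Osthus~\cite{CEGKO} proved it for the random regular graph $G_{n,d}$, as conjectured in~\cite{BKS}. Dragani\'c, Kim, Lee, Munh\'a Correia, Pavez-Sign\'e and Sudakov~\cite{DKLMPS} extended this to $(n,d,\lambda)$-graphs.

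Much less is known for trees. Balogh, Csaba and Samotij~\cite{BCS} determined the resilience of $G_{n,p}$ with respect to almost spanning trees. For spanning trees, the sparse bandwidth theorem of Allen, B\"ottcher, Ehrenm\"uller and Taraz~\cite{ABET} gives resilience $1/2-\eps$ when $p\ge C(\log n/n)^{1/3}$; see~\cite{ABKN} for recent work on general bounded degree subgraphs. To our knowledge, all previous results giving this resilience for $\cT(n,\Delta)$ require the degrees to be polynomial in $n$.

\subsection{New results}

Our first result settles the problem for $G_{n,p}$ down to the connectivity threshold.

\begin{theorem}\label{thm:gnp}
Fix $\eps>0$ and $\Delta\in\mathbb N$. If $p\ge(1+\eps)\log n/n$, then $G_{n,p}$ is a.a.s.~$(1/2-\eps)$-resiliently $\cT(n,\Delta)$-universal.
\end{theorem}

Regular graphs have no isolated vertices, and for them we can go far below logarithmic degree.

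\begin{theorem}\label{thm:reg}
There is an absolute constant $C$ such that the following hold for all fixed $\eps>0$ and $\Delta\in\mathbb N$.
\begin{enumerate}[label=(\roman*)]
\item If $n$ is large and $d/\lambda\ge(\log\log n)^C$, then every $(n,d,\lambda)$-graph is $(1/2-\eps)$-resiliently $\cT(n,\Delta)$-universal.
\item If $(\log\log n)^C\le d<n$, then $G_{n,d}$ is a.a.s.~$(1/2-\eps)$-resiliently $\cT(n,\Delta)$-universal.
\end{enumerate}
\end{theorem}

Even when no edges are deleted, Theorem~\ref{thm:gnp} strengthens the tree universality theorems of~\cite{CLZ,Mon}, and Theorem~\ref{thm:reg} strengthens that of~\cite{HMMP} for fixed $\Delta$. Both follow from one deterministic statement, whose case $d=n$ is the theorem of Koml\'os, S\'ark\"ozy and Szemer\'edi. Here $e(X,Y)$ counts the ordered pairs $(x,y)\in X\times Y$ which form an edge.

\begin{theorem}\label{thm:main}
Let $\eps>0$ and $\Delta\in\mathbb N$, let $n$ be sufficiently large, and let $\beta\coloneqq(\log\log n)^{-10^5}$. Suppose that $G$ is an $n$-vertex graph and $d>0$ is such that
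\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} all degrees lie between $\eps d$ and $d/\eps$;
\item\label{G2} all but at most $\beta n$ vertices have degree at least $(1/2+\eps)d$;
\item\label{G3} $e(X,Y)\le\frac dn|X||Y|+\beta d\sqrt{|X||Y|}$ for all $X,Y\subseteq V(G)$.
\end{enumerate}
Then $G$ is $\cT(n,\Delta)$-universal.
\end{theorem}

We have not optimised the exponent $10^5$. The bound on $p$ in Theorem~\ref{thm:gnp} cannot be lowered to $(1-\eps)\log n/n$, because of isolated vertices. The constant $1/2$ cannot be increased in Theorem~\ref{thm:gnp} or~\ref{thm:reg}: by the local lemma, the graphs in question have a bipartition which splits every neighbourhood almost evenly, and deleting the crossing edges disconnects them.

Our method does not reach constant degree. In particular, we do not settle whether Theorem~\ref{thm:reg}(ii) holds for every fixed $d\ge d_0(\eps,\Delta)$, as the result of~\cite{CEGKO} would suggest.

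\subsection{Organisation of the paper}

Section~\ref{sec:outline} describes the strategy and Section~\ref{sec:prelim} contains general tools. In Section~\ref{sec:res} we embed trees with the help of a reservoir of nearly linear size. In Section~\ref{sec:net} we construct much sparser networks. We combine these to prove Theorem~\ref{thm:main} in Section~\ref{sec:abs}, and deduce Theorems~\ref{thm:gnp} and~\ref{thm:reg} in Section~\ref{sec:app}.

\section{Outline of the proof of Theorem~\ref{thm:main}}\label{sec:outline}

Let $T\in\cT(n,\Delta)$. We set aside a small set $Y$ in which every vertex has many neighbours. With its help we can embed most of $T$ so that all uncovered vertices lie in $Y$ (Lemma~\ref{lem:finish}). So it is enough to prepare a small subtree of $T$ which can absorb any subset of $Y$ of the right size. If $T$ has many leaves, this is done with a robust matching. Suppose instead that $T$ has few leaves, so that most of its vertices lie on long paths of vertices of degree two.

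We then use iterative absorption, in the spirit of~\cite{KKO}. One round trades $Y$ for a set $R$ of at most half the size. First we build a structure which turns any leftover in $Y$ into a few long paths, called segments (Lemma~\ref{lem:segments}). Then we build a set $R$ through which these segments can be threaded into a copy of part of $T$ (Lemma~\ref{lem:route}). After $O(\log\log n)$ rounds the leftover is small enough to be absorbed directly.

The main difficulty is that $R$ has to be chosen before the segments are known, and is too sparse to support the usual tree embedding methods. The branching pieces of $T$ must therefore be planted in $R$ beforehand, and the embedding must be steered towards a planted copy of the correct piece. Reaching a rare piece takes many steps, and these steps pass through other branching pieces.

We overcome this as follows. A path of $T$, together with what hangs from it, is encoded as a word. We plant such words in a layered expander whose other edges get random letters. A linear algebra argument (Lemma~\ref{lem:cube}) shows that almost every planted word keeps exponentially many alternative routes, whatever admissible routes were chosen before. A counting argument (Lemma~\ref{lem:thin}) shows that these routes spread out in many layers. Thus routes going forwards in one expander can be joined to routes going backwards in another, provided that we do not prescribe where they meet. The few failures are repaired with universal trees.

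Several other ingredients are adapted from earlier work. We use the embedding method of~\cite{FFP,FP} with rollback (see~\cite{DKN}), and Montgomery's robust matchings~\cite{Mon}. Lemma~\ref{lem:cover} is a version of a covering lemma of Glebov, Johannsen and Krivelevich (see~\cite{Mon}). Permutation networks were used to embed trees in~\cite{CLZ,HMMP}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Until Section~\ref{sec:app}, we fix $0<\eps<1/10$, $\Delta\ge2$ and a graph $G$ as in Theorem~\ref{thm:main}. Implicit constants depend only on $\eps$ and $\Delta$, and we ignore rounding where it is irrelevant. Set
\[
p\coloneqq d/n,\qquad \tau\coloneqq\lceil(\log\log n)^7\rceil,\qquad t\coloneqq2\tau+3,\qquad n_0\coloneqq2^{-\tau}n,\qquad \Lambda\coloneqq e^{(\log\log n)^3}.
\]
Increasing $\beta$ weakens the hypotheses, so from now on we take $\beta\coloneqq\tau^{-10^4}$. We write $d(x,Y)$ for the number of neighbours of $x$ in $Y$. By~\ref{G3}, for every set $Y$,
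\begin{equation}\label{eq:typ}
d(x,Y)\le p|Y|+\sqrt\beta\,d\quad\text{for all but at most $\beta n$ vertices $x$.}
\end{equation}

In a rooted tree $T$, we write $T_v$ for the subtree formed by $v$ and its descendants, and a \emph{leaf} is a vertex with no children. A path is \emph{downward} if it moves away from the root. The vertices \emph{hanging} from a vertex $v$ of a downward path are those in the trees $T_u$, where $u$ is a child of $v$ off the path.

\subsection{Trees and networks}

We use three standard facts.

First, a tree with at least $a$ vertices and maximum degree at most $\Delta$ can be partitioned into subtrees with between $a$ and $O(a)$ vertices. To see this, repeatedly cut off a minimal $T_v$ with at least $a$ vertices, and merge the remainder with an adjacent part.

Second, there is a rooted tree $U_s$ with $e^{O(\log^2s)}$ vertices and maximum degree at most $\Delta+2$ which contains, root on root, every rooted tree with at most $s$ vertices and maximum degree at most $\Delta$. Take a path on $s$ vertices starting at the root, and give each of its vertices $\Delta$ further children, each the root of a copy of $U_{\lfloor s/2\rfloor}$. To embed a tree, follow the largest child along the path. Note that $|U_\Lambda|=2^{o(\tau)}$ and $|U_{\log^3n}|=\Lambda^{o(1)}$.

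Third, the \emph{Bene\v s network} (see~\cite[Section~3.2]{Lei}) has $2a+1$ layers of $2^a$ vertices and maximum degree at most $4$. Every bijection from its first layer to its last is realised by vertex-disjoint paths of length $2a$.

\subsection{Pseudo-cubes}

Let $\cF$ be a finite set of $k$-tuples. The \emph{$i$-line} of $f\in\cF$ consists of the members of $\cF$ which agree with $f$ outside coordinate $i$. We denote its size by $z_i(f)$. The next lemma passes from lines which are long on average to lines which are all long. Families of the latter kind, called pseudo-cubes, arise in learning theory~\cite{DS}. The proof adapts polynomial arguments from that area~\cite{HMMS,Pab}.

\begin{lemma}\label{lem:cube}
Let $\cF\ne\varnothing$, let $K_1,\dots,K_k\ge0$ be integers, and let $f$ be uniformly random in $\cF$. Then there is a set $S\subseteq[k]$ with
\[
k-|S|\le\sum_{i=1}^k\mathbb E\big[\min\{1,K_i/z_i(f)\}\big]
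\]
and a non-empty subset $\cG$ of the projection $\cF|_S$ such that, for every $i\in S$, all $i$-lines of $\cG$ have more than $K_i$ members.
\end{lemma}

\begin{proof}
Regard the entries as real numbers. Call $S$ \emph{full} if such a family $\cG\subseteq\cF|_S$ exists; the empty set is full. The \emph{heavy set} of a monomial is the set of $i$ for which its degree in $x_i$ is at least $K_i$. We claim that the monomials with full heavy sets span $\mathbb R^{\cF}$.

Suppose that $S$ is not full. Then we can list $\cF|_S$ as $f_1,f_2,\dots$ so that each $f_a$ has an $i$-line of size at most $K_i$ within $\{f_a,f_{a+1},\dots\}$, for some $i\in S$. By interpolation, some polynomial in $(x_j)_{j\in S}$, of degree less than $K_i$ in $x_i$, equals $1$ at $f_a$ and vanishes at all later points. These polynomials span the functions on $\cF|_S$. Given a monomial with heavy set $S$, use them to rewrite its factor in the variables $(x_j)_{j\in S}$. This expresses it on $\cF$ in terms of monomials whose heavy sets are proper subsets of $S$. The claim follows by induction.

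Choose a basis of $\mathbb R^{\cF}$ among the monomials with full heavy sets. On an $i$-line of size $z$, the monomials of degree less than $K_i$ in $x_i$ span a space of dimension at most $\min\{z,K_i\}$. So at most $\sum_{f\in\cF}\min\{1,K_i/z_i(f)\}$ members of the basis omit $i$ from their heavy set. Averaging over the basis gives the required $S$.
\end{proof}

\section{Building inside a reservoir}\label{sec:res}

Call a set $U$ \emph{rich} if $d(x,U)\ge\eps p|U|/2$ for all $x$, and $d(x,U)\ge(1/2+\eps/2)p|U|$ for all $x$ of degree at least $(1/2+\eps)d$.

\begin{lemma}\label{lem:part}
There is a partition of $V(G)$ into rich sets $V_0,W_1,W_1',W_2,W_2'$ with $|W_i|,|W_i'|=(1\pm\eps/10)q_in$, where $q_1\coloneqq\tau^{-1}$ and $q_2\coloneqq\tau^{-90}$.
\end{lemma}

\begin{proof}
Applying~\ref{G3} to the ends of an edge gives $p+\beta d\ge1$, so $d\ge1/(2\beta)$. Cut $V(G)$ into blocks of $\Theta(d)$ vertices. Assign the vertices to the five classes independently, with the appropriate probabilities. For each block and each neighbourhood, consider the event that some class does not receive $1\pm\eps/10$ times its expected share. By Chernoff's bound, each event has probability at most $e^{-\sqrt d}$. Each depends on $O(d^2)$ others, so the local lemma applies.
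\end{proof}

In this section $(W,W',q)$ is either of the triples $(W_i,W_i',q_i)$. We call $(W,W')$ a \emph{reservoir} of \emph{capacity} $h\coloneqq qn/\tau$. A \emph{claim} by a vertex $x\in V(G)$ is an edge of $G$ directed from $x$ to a vertex of $W$.

\begin{lemma}[cf.~\cite{FFP,FP}]\label{lem:claims}
There is a non-empty family of \emph{valid} sets of claims, closed under taking subsets, in which no vertex is claimed twice and which has the following property. If a valid set has fewer than $h$ claims, fewer than $\tau$ of them by $x$, then it stays valid after adding some new claim by $x$.
\end{lemma}

\begin{proof}
Form a bipartite graph between $\tau$ clones of each vertex of $G$ and the set $W$. Every set of $s\le2h$ clones has at least $2s$ neighbours. Otherwise the corresponding set $X$ of vertices has a neighbourhood $Y$ in $W$ with $|Y|\le\min\{4h,2\tau|X|\}$. Then~\ref{G3} gives $e(X,Y)=o(qd|X|)$, although $W$ is rich.

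Given a matching $M$ and a set $S$ of clones, put $b(S)\coloneqq|N(S)\setminus V(M)|-|S\setminus V(M)|$. Call $M$ good if $b(S)\ge0$ whenever $|S|\le2h$. The valid sets are those arising from good matchings. The empty matching is good, and deleting an edge never decreases $b(S)$.

Let $M$ be good with $|M|<h$, and let $x$ be an unmatched clone. Call $S$ tight if $|S|\le2h$ and $b(S)=0$. Since $b(S)\ge|S|-|M|$, tight sets have size less than $h$. As $b$ is submodular, unions of tight sets are tight. Let $S_0$ be the union of all tight sets avoiding $x$. Since $b(S_0\cup\{x\})\ge0$, there is an unmatched $y\in N(x)\setminus N(S_0)$. Then $M+xy$ is good.
\end{proof}

We always maintain a valid set of claims and a set of \emph{used} vertices of $W'$. The unclaimed vertices of $W$ and the unused vertices of $W'$ are \emph{free}. Claims allow us to grow trees from any vertex, and claims can be released. We can also obtain a set of \emph{fresh} vertices by growing a path and ignoring its edges. To \emph{build} a structure means to create it out of free vertices. Vertices given in the hypothesis of a lemma are never free.

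Throughout, we assume that at most $h/2$ vertices of the reservoir are not free, apart from temporary trees, and that each vertex holds $O(\sqrt\tau)$ claims. We check this when the lemmas are applied.

\begin{lemma}\label{lem:cherry}
Let $X,Y\subseteq V(G)\setminus W'$ be disjoint sets of size at least $\beta^{1/4}n$.
\begin{enumerate}[label=(\roman*)]
\item At least $(1/2+\eps/4)|W'|$ free vertices $z\in W'$ satisfy $d(z,X)\ge\eps p|X|/10$.
\item The number of paths $xzy$ with $x\in X$, $y\in Y$ and $z\in W'$ free is between $\eps^3/200$ and $2$ times $p^2|W'||X||Y|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $e(X,W')\ge(1/2+\eps/2-o(1))p|X||W'|$. By~\eqref{eq:typ}, all but $\beta n$ vertices have at most $(1+o(1))p|X|$ neighbours in $X$. The others account for $O(\beta nd)=o(p|X||W'|)$ edges. Since $h=o(|W'|)$, this gives~(i). Applying~(i) to both $X$ and $Y$ gives the lower bound in~(ii). The upper bound follows from~\eqref{eq:typ}, as the exceptional vertices are the middles of only $O(\beta nd^2)$ paths.
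\end{proof}

\begin{lemma}\label{lem:link}
Let $2\le b\le\Delta^4$ and $a\ge1$ be integers, and let $2a+2\le\ell\le\sqrt n$. If $X$ and $Y$ are disjoint sets of size at least $nb^{-a}$, then we can build a path of length $\ell$ from some vertex of $X$ to some vertex of $Y$.
\end{lemma}

\begin{proof}
Write $\ell-2=a_1+a_2$ with $a_1,a_2\ge a$. From a subset of $X$, grow a forest of depth $a_1$ whose $i$-th level has $\lceil b^{i-a_1}h/\tau\rceil$ vertices, using at most $b$ claims per vertex. Do the same from $Y$ with $a_2$. These forests have $o(h)$ vertices. Join their last levels using Lemma~\ref{lem:cherry}, and release the new claims which are not on the resulting path.
\end{proof}

We record two consequences. Any two vertices can be joined by a path of any length between $4\log n$ and $\sqrt n$. Also, given disjoint sets with $|X|\le|Y|$, we can build disjoint paths of length $t$ (or $t+1$) from all but at most $n_0$ vertices of $X$ to distinct vertices of $Y$. We call this \emph{linking} $X$ to $Y$.

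\begin{lemma}\label{lem:cover}
Let $T$ be a rooted tree of maximum degree at most $\Delta$ whose root has been placed outside a set $X$. Let $Q\subseteq V(T)$ satisfy $|Q|\ge\tau\sqrt{n|X|}$. Then we can embed the rest of $T$ on $X$ and free vertices, so that every vertex of $X$ is the image of a vertex of $Q$.
\end{lemma}

\begin{proof}
Let $b\coloneqq\Delta^4$. For each $j\ge0$ with $x_j\coloneqq2^{-j}|X|\ge1$, let $\ell_j\coloneqq2\lceil\log_b(2n/x_j)\rceil+2$. We select $2\lceil x_j\rceil$ downward paths of length $\ell_j$ for each $j$, starting with the largest $j$. To select one, take a deepest remaining vertex of $Q$ and the path to it from its ancestor $u$ at distance $\ell_j$. Then remove $V(T_u)$ from $Q$. This removes at most $\Delta^{\ell_j+1}=O(\sqrt{n/x_j})$ vertices, and so $O(\sqrt{n|X|})$ in total. Hence $\Omega(\tau\sqrt n)$ vertices of $Q$ always remain, and the deepest has depth at least $\ell_j$.

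Treat the paths in the reverse order. When a path with top vertex $u$ is reached, no proper descendant of $u$ has been embedded. Embed $u$ and its remaining ancestors by claims. If the path can now be embedded so that it ends at an uncovered vertex of $X$, with free internal vertices and a valid set of claims, then do so. Otherwise the path \emph{fails}, and we embed it by claims.

Suppose that at most $x_j$ vertices of $X$ are uncovered before the paths with index $j$ are treated, but more than $x_j/2$ are uncovered afterwards. Then at least $x_j$ of these paths failed. By Lemma~\ref{lem:link} we could now join the image of the top of a failed path to an uncovered vertex of $X$ by a path of length $\ell_j$. As subsets of valid sets are valid, this was also possible when the path failed, a contradiction. So $X$ is eventually covered. Embed the rest of $T$ by claims.
\end{proof}

The next lemma embeds the bulk of the tree. Its proof keeps the degrees into the uncovered set balanced by an approachability argument in the style of Blackwell~\cite{Bla}.

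\begin{lemma}\label{lem:finish}
Let $(W,W')=(W_2,W_2')$, with all vertices free, and let $V_0\subseteq U\subseteq V(G)\setminus(W\cup W')$. Let $F$ be a rooted forest of maximum degree at most $\Delta$ with $|U|+\lfloor h/4\rfloor$ vertices, whose components have at least $n/\tau^5$ vertices each. For each root, specify a vertex outside $U\cup W\cup W'$, using no vertex more than $\Delta$ times. Then $F$ embeds into $U\cup W\cup W'$ so that $U$ is covered and each root is adjacent to its specified vertex.
\end{lemma}

\begin{proof}
Let $\gamma\coloneqq\tau^{-190}$, $\xi\coloneqq\gamma^5$ and $\theta\coloneqq\gamma^8$. We treat the specified vertices as images of parents of the roots. Choose a subtree $F_v$ with between $h/(10\Delta)$ and $h/8$ vertices. Partition $F-F_v$ into subtrees with $\Theta(\theta n)$ vertices, called \emph{pieces}, and order them from the roots downwards.

For a set $S$, let $\rho_S(x)\coloneqq d(x,S)/(p|S|)$. We use the inner product $\langle f,f'\rangle\coloneqq\frac1n\sum_xf(x)f'(x)$. By~\eqref{eq:typ}, $\|\rho_S\|=O(1)$ whenever $|S|\ge\beta^{1/4}n$. Let $U'$ denote the uncovered part of $U$, and let $f\coloneqq\rho_{U'}-\rho_U$. We embed pieces for as long as $|U'|\ge2\gamma n$, maintaining that $\|f\|^2\le\xi$.

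\emph{Choosing a place for the next piece.}
Let $\varphi(y)\coloneqq\frac1d\sum_{x\in N(y)}f(x)$. The average $\bar\varphi(S)$ of $\varphi$ over a set $S$ equals $\langle f,\rho_S\rangle$. Since $|f|=O(1/\gamma)$, applying~\ref{G3} to the level sets of $|f|$ gives
\[
|\bar\varphi(S)|\le\|f\|+O\big(\beta n/(\gamma|S|)\big)\le2\sqrt\xi\qquad\text{whenever }|S|\ge\gamma^6n.
\]
Split $U'$ into $s\coloneqq1/\xi$ classes $A_1,\dots,A_s$ of equal size $a\ge\gamma^6n$, in increasing order of $\varphi$. For $j\ge2$, we have $\varphi\ge\omega_j\coloneqq\bar\varphi(A_{j-1})$ on $A_j$. Join two classes if $e(A_j,A_k)\ge\eps pa^2/10$.

As $V_0\subseteq U$ is rich and $\|f\|^2\le\xi$, all but $O(\xi n)$ vertices satisfy $\rho_{U'}\ge1/2+\eps/4$. So all but an $O(\xi/\gamma)$-fraction of the classes satisfy $e(A_j,U')\ge(1/2+\eps/5)pa|U'|$. By~\ref{G3}, each such class is joined to at least $(1/2+\eps/20)s$ others. By Dirac's theorem, some matching avoids $A_1$ and covers all but an $O(\xi/\gamma)$-fraction of the classes. Averaging over it, we find joined classes $A_j,A_k$ with $\omega_j\ge\omega_k$ and
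\begin{equation}\label{eq:pair}
(\omega_j+\omega_k)/2\ge\bar\varphi(U')-O(\xi^{3/2}/\gamma).
\end{equation}
Pass to non-empty sets $A\subseteq A_j$ and $B\subseteq A_k$ such that $G[A,B]$ has minimum degree $\Omega(pa)$. By~\ref{G3}, $|A|,|B|=\Omega(a)$. Let $W'_A$ and $W'_B$ be the sets given by Lemma~\ref{lem:cherry}(i) for $A$ and $B$.

\emph{Embedding the piece.}
Assign the larger colour class of the piece to $A$ and the other to $B$, and embed the vertices from the top down. Suppose that the next vertex is assigned to $A$, the other case being symmetric, and that its parent has image $x$. Place it by the first possible rule:
\begin{enumerate}[label=(\arabic*)]
\item on an uncovered neighbour of $x$ in $A$;
\item on a free neighbour of $x$ in $W'_B$;
\item on a vertex claimed by $x$.
\end{enumerate}
At any moment, let $S$ be the set of vertices covered by rule~(1) for this piece. Call $x$ \emph{stuck} if it is exceptional in~\ref{G2}, or exceptional in~\eqref{eq:typ} for $S$ or for the complement in $W'$ of the free part of $W'_A$ or of $W'_B$. At most $4\beta n$ vertices are stuck. The two complements have size at most $|W'|/2$, so rule~(3) has only been applied when $x$ is stuck. If $x$ is not stuck and was itself chosen by rule~(1) or~(2) for this piece, then rule~(1) was applied, because $|S|=o(a)$. Hence every vertex not placed by rule~(1) is the root of the piece, or has a parent or grandparent with a stuck image. There are $O(\beta n)$ such vertices in each piece, and $o(h)$ altogether.

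By~\eqref{eq:pair}, the final set $S$ satisfies $\bar\varphi(S)\ge\bar\varphi(U')-O(\xi^{3/2}/\gamma)$. Removing $S$ from $U'$ adds $\alpha(\rho_{U'}-\rho_S)$ to $f$, where $\alpha\coloneqq|S|/|U'\setminus S|=O(\theta/\gamma)$. So $\|f\|^2$ increases by at most
\[
2\alpha\big(\bar\varphi(U')-\bar\varphi(S)\big)+O(\alpha^2)\le O(\alpha\gamma^{13/2}).
\]
The values of $\alpha$ sum to at most $1/\gamma$, so the bound $\|f\|^2\le\xi$ is maintained.

\emph{Covering the rest.}
The pieces have at least $|U|+h/9$ vertices in total, so we do reach $|U'|<2\gamma n$. At most $h/4+2\gamma n$ vertices of $F$ remain. Embed the remaining pieces and $v$ by claims. Then apply Lemma~\ref{lem:cover} to $F_v$, with $Q\coloneqq V(F_v)$ and $X\coloneqq U'$.
\end{proof}

\section{On the existence of sparse flexible networks}\label{sec:net}

From now on everything is built in the reservoir $(W_1,W_1')$, so $h=n/\tau^2$. We first show that even very small sets can be joined by a subdivided quasirandom graph.

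\begin{lemma}\label{lem:virtual}
There is $\kappa=\kappa(\eps)\in(0,1)$ such that, for every sufficiently small constant $\eta>0$, there is a constant $D$ for which the following holds. Let $n_0\le N\le n/\tau^5$ and $t\le\ell\le3t$, and let $X,X'$ be disjoint sets with between $N$ and $3N$ vertices each. Then we can build internally disjoint paths of length $\ell$ which form a subdivision of a bipartite multigraph $K$ between $X$ and $X'$, with at most $DN$ edges and maximum degree $O(\sqrt\tau)$, such that
\[
\kappa\sigma\sigma'DN\le e_K(S,S')\le\sigma\sigma'DN/\kappa
\]
whenever $S\subseteq X$ and $S'\subseteq X'$ satisfy $\sigma\coloneqq|S|/|X|\ge\eta$ and $\sigma'\coloneqq|S'|/|X'|\ge\eta$.
\end{lemma}

\begin{proof}
Write $\ell-2=a+a'$ with $a,a'\ge\tau$, and let $z\coloneqq\lceil h/(\tau N)\rceil\le2^\tau$. Repeat the following $DN$ times. From every vertex of $X$ grow a tree with at most two children per vertex, $O(z+\tau)$ vertices and exactly $z$ leaves, all at depth $a$. Do the same from $X'$ with depth $a'$. This uses $o(h)$ vertices. Among all paths of length two from a leaf on one side to a leaf on the other through a free vertex of $W'$, choose one uniformly at random. It extends to a path of length $\ell$ from $X$ to $X'$. Keep this path unless one of its ends already has degree at least $\sqrt\tau$ in $K$, and release everything else.

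By Lemma~\ref{lem:cherry}(ii), there is $\kappa=\kappa(\eps)$ such that, whenever $\sigma,\sigma'\ge\eta^3$, each chosen path joins $S$ to $S'$ with probability between $4\kappa\sigma\sigma'$ and $\sigma\sigma'/(4\kappa)$, conditionally on the past. Let $D$ be large, and apply Chernoff's bound and a union bound over at most $2^{6N}$ pairs of sets. With positive probability, every such pair is joined by between $2\kappa\sigma\sigma'DN$ and $\sigma\sigma'DN/\kappa$ chosen paths. Only $o(N)$ vertices reach degree $\sqrt\tau$. So the number of discarded paths is at most $4\eta^3DN/\kappa\le\kappa\eta^2DN$.
\end{proof}

We now fix $C_1\coloneqq108/\kappa^2$ and $C_2\coloneqq100C_1^3$. We then fix $\eta\le10^{-3}$, small enough for Lemma~\ref{lem:virtual} and such that
\begin{equation}\label{eq:eta}
(20\eta)^{1/40}<\kappa/(4C_2),
\end{equation}
and we take the corresponding $D$. Let $\ell_0\coloneqq2\tau t$.

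\begin{lemma}\label{lem:conc}
Let $|X|\le n/\tau^6$ and $m\ge n_0$. Using $O(\tau^2|X|)$ vertices, we can build a \emph{concentrator of capacity $m$}: a graph with a set of $O(m)$ \emph{hubs} in which any at most $m$ vertices of $X$ can be joined to distinct hubs by disjoint paths of length $\ell_0$. The interiors of these paths avoid $X$ and the hubs.
\end{lemma}

\begin{proof}
We make $2\tau$ steps, each replacing $X$ by a new set. If $|X|\le m/\eta$, grow a path of length $t$ from each vertex and take the ends. Otherwise, apply Lemma~\ref{lem:virtual} with $\ell=t$ to $X$ and a fresh set $X'$ of size $\lceil|X|/2\rceil$. Let $S_0\subseteq X$ be maximal subject to $|N_K(S_0)|\le|S_0|\le2\eta|X|$. Any $\eta|X|$ vertices have at least $(1-\eta)|X'|$ neighbours, so $|S_0|<\eta|X|$. By maximality and Hall's theorem, any at most $\eta|X|$ vertices of $X\setminus S_0$ can be matched into $X'$. Grow a path of length $t$ from each vertex of $S_0$. The new set consists of $X'$ and the ends of these paths, and has size at most $0.7|X|$. After $2\tau$ steps we have at most $m/\eta$ vertices.
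\end{proof}

\begin{lemma}\label{lem:match}
Let $|Z|\le n/\tau^6$ and $0\le r\le|Z|$. We can build sets $A$ and $B$ of size $O(\tau|Z|+n_0\log n)$, and a bipartite subgraph of $G$ between $A$ and $B\cup Z$ of maximum degree $O(\sqrt\tau)$, which has a perfect matching between $A$ and $B\cup Z'$ for every $Z'\subseteq Z$ of size $r$.
\end{lemma}

\begin{proof}
Let $N\coloneqq4|Z|+n_0$ and $m\coloneqq N/100$. Apply Lemma~\ref{lem:virtual} with $\ell=t$ to fresh sets $X,X'$ of size $2N$. Any $m$ vertices of $X$ and any $m$ vertices of $X'$ span an edge of $K$. Fix $P_0\subseteq X$ and $Q_0\subseteq X'$ of size $N$, and let $\Gamma(S)\coloneqq N_K(S)\cap(P_0\cup Q_0)$. Let $S_0\subseteq X\cup X'$ be maximal subject to $|\Gamma(S_0)\setminus S_0|\le|S_0|\le3m$. Then $|S_0|<2m$, as otherwise $|\Gamma(S_0)|\ge N-m$. By maximality, $|\Gamma(S)\setminus S_0|\ge|S|$ for every $S$ disjoint from $S_0$ with $|S|\le m$.

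Avoiding $S_0$, choose $P\subseteq X$ of size $N+r$ containing $P_0\setminus S_0$, then $Q\subseteq X'$ of size $N$ containing $Q_0\setminus S_0$, and $Z^*\subseteq X'\setminus Q$ of size $|Z|$. For every $Z''\subseteq Z^*$ of size $r$, the graph $K$ has a perfect matching between $P$ and $Q\cup Z''$. Indeed, if a subset of $P$ violates Hall's condition, then so does the set of its non-neighbours. Both sets would have more than $m$ vertices, which is impossible.

Join $Z$ bijectively to $Z^*$ by disjoint paths of even length, all but $n_0$ of length $t+1$ and the rest of length $O(\log n)$. Take these paths together with the subdivision of $K[P\cup Q\cup Z^*]$. Since $t$ is odd, this graph is bipartite, and the matchings above extend along the paths to the required ones.
\end{proof}

A \emph{track} of width $N$ and length $L$ is a multigraph with layers $X_0,\dots,X_L$, each of size between $(1-4\eta)N$ and $N$. Its edges join consecutive layers, and each pair of consecutive layers satisfies the following.
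\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} Every vertex of one layer sends at most $D/\kappa$ edges to the other.
\item\label{T2} Sets $S,S'$ of size at least $\eta N$, one in each layer, span at least $\kappa D|S||S'|/N$ edges.
\item\label{T3} Sets $S,S'$ of size at most $\eta N$, one in each layer, span at most $10\eta D(|S|+|S'|)/\kappa$ edges.
\end{enumerate}
A \emph{passage} is a path of length $L$ from $X_0$ to $X_L$.

We can build a track in which each edge is a path of length $t$ in $G$. Take fresh layers of size $N$ and apply Lemma~\ref{lem:virtual} to each consecutive pair. In each pair, delete the vertices violating~\ref{T1}; there are fewer than $\eta N$ on each side. Also delete a maximal set $S_0$ of at most $3\eta N$ vertices spanning at least $10\eta D|S_0|/\kappa$ edges. Any $3\eta N$ vertices span at most $9\eta^2DN/\kappa$ edges, so $|S_0|<\eta N$, and maximality gives~\ref{T3}.

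Given a family $\cP$ of passages, call a layer \emph{wide} if $\cP$ visits more than $\eta N$ of its vertices. Call step $j\in[L]$ \emph{thin} if neither $X_{j-1}$ nor $X_j$ is wide.

\begin{lemma}\label{lem:thin}
If $|\cP|\ge N(D/C_2)^L$, then fewer than $L/20$ steps are thin.
\end{lemma}

\begin{proof}
Suppose not. By~\ref{T3}, the edges between the visited vertices in a thin step can be oriented so that all outdegrees are at most $20\eta D/\kappa$. Every passage of $\cP$, read in one of its two directions, follows this orientation in at least $L/40$ thin steps. We specify a passage by this direction, the set of these steps, its first vertex, and then its edges. Hence
\[
|\cP|\le2\cdot2^L\cdot N(D/\kappa)^L(20\eta)^{L/40},
\]
which contradicts~\eqref{eq:eta}.
\end{proof}

Consider a finite alphabet with a positive probability distribution $\pi$, in which each letter has a non-negative \emph{size}. Extend $\pi$ to words multiplicatively. Call a word $u$ \emph{plain} if $\pi(u)\ge3^{-|u|}$. Thus there are at most $3^L$ plain words of length $L$.

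\begin{lemma}\label{lem:plant}
Consider a track of width $N$ and length $L=L^-+L^+$, and plain words $u_1,\dots,u_k$ of length $L$, where $k\le\eta N$. Then there are a labelling of the edges by letters, distinct vertices $x_1,\dots,x_k\in X_{L^-}$, and a set of at least $(1-12\cdot3^{-L})k$ \emph{live} indices, with the following properties. Call $(j,-)$ and $(j,+)$ the \emph{halves} of $j$. There is a non-empty family of \emph{consistent} partial assignments of paths to halves of live indices, closed under restriction, such that:
\begin{enumerate}[label=(\roman*)]
\item a path assigned to $(j,-)$ runs from $X_0$ to $x_j$ and spells the first $L^-$ letters of $u_j$, and a path assigned to $(j,+)$ runs from $x_j$ to $X_L$ and spells the others;
\item paths assigned to different indices are vertex-disjoint;
\item every consistent assignment extends consistently to any unassigned half $(j,\pm)$ of a live index in at least $D^{L^\pm}C_1^{-L}$ ways.
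\end{enumerate}
Moreover, the total size of the labels exceeds that of the letters of $u_1,\dots,u_k$ by at most three times the number of edges times the mean size of a letter under $\pi$.
\end{lemma}

\begin{proof}
Suppose that at most $\eta N$ vertices of each layer are forbidden. Working back from the last layer and using~\ref{T2}, we find at least $N/2$ allowed vertices in each layer, each sending at least $\kappa D/2$ edges to those chosen in the next layer. So at least $(N/2)(\kappa D/2)^L$ passages avoid the forbidden vertices.

Choose $(P_1,\dots,P_k)$ uniformly among all $k$-tuples of vertex-disjoint passages. Write $u_j$ along $P_j$, and label all other edges independently according to $\pi$. Let $\chi$ be the labelling, and let $x_j$ be the vertex of $P_j$ in $X_{L^-}$. Let $\cF$ be the set of all tuples of disjoint passages whose $j$-th member spells $u_j$ and visits $x_j$, for every $j$. Each of these tuples produces $\chi$ with the same probability, namely $\prod_e\pi(\chi(e))/\prod_j\pi(u_j)$. Hence, given $\chi$ and $x_1,\dots,x_k$, our tuple is uniform in $\cF$. We view $\cF$ as a set of $2k$-tuples indexed by the halves.

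Fix $j$ and condition on all passages other than $P_j$. Let $\mathcal A$ be the set of passages avoiding them. Let $Z(\chi,x)$ be the number of members of $\mathcal A$ which visit $x$ and spell $u_j$. The probability of obtaining $\chi$ and $x_j=x$ is $\pi(\chi)Z(\chi,x)/(|\mathcal A|\pi(u_j))$, where $\pi(\chi)$ is the product over the edges outside the other passages. Summing over $\chi$ and $x$ gives
\[
\mathbb P\big[Z(\chi,x_j)\le(\kappa D/36)^L\big]\le\frac{N(\kappa D/36)^L}{|\mathcal A|\pi(u_j)}\le2\cdot6^{-L}\le3^{-L}.
\]
Now $Z(\chi,x_j)=Z^-Z^+$, where $Z^\pm$ is the size of the $(j,\pm)$-line of our tuple in $\cF$. By~\ref{T1}, $Z^\pm\le(D/\kappa)^{L^\pm}$. So with probability at least $1-3^{-L}$ we have $Z^\pm\ge D^{L^\pm}(\kappa^2/36)^L$. With $K^\pm\coloneqq\lfloor D^{L^\pm}C_1^{-L}\rfloor$, it follows that
\[
\mathbb E\big[\min\{1,K^\pm/Z^\pm\}\big]\le2\cdot3^{-L}.
\]

By Markov's inequality, we can fix $\chi$ and $x_1,\dots,x_k$ so that the bound on the sizes holds and the sum in Lemma~\ref{lem:cube} is at most $12\cdot3^{-L}k$. Let $S$ and $\cG$ be given by that lemma. Call $j$ live if both of its halves lie in $S$. The consistent assignments are the restrictions of members of $\cG$.
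\end{proof}

\section{Finding an absorbing subtree}\label{sec:abs}

Set
\[
\ell_1\coloneqq\tau^8(t+2)-t,\qquad g\coloneqq\ell_1+\ell_0+3t,\qquad \ell_2\coloneqq\lceil20\log^2n\rceil .
\]
Note that $g=\Theta(\tau^9)$. We begin by turning an arbitrary leftover into a few long paths.

\begin{lemma}\label{lem:segments}
Let $n/\log^{100}n\le|Y|\le n/\tau^9$ and $0\le y\le|Y|$. We can build a set $B$ of size $O(\tau^2|Y|)$, with disjoint subsets $S^-,S^+$ of equal size $O(|Y|/\tau^7)$, such that for every $Y'\subseteq Y$ of size $y$ the set $B\cup Y'$ can be partitioned into $|S^-|$ paths of length $\ell_1$ from $S^-$ to $S^+$.
\end{lemma}

\begin{proof}
Let $m\coloneqq\tau^8$. By adding fewer than $m$ fresh vertices to $Y$ and to every $Y'$, we may assume that $m$ divides $y$. Split $Y$ into sets $Y_1,\dots,Y_m$ of size at most $am$, where $a\coloneqq\lceil|Y|/m^2\rceil$. For each pair $\{i,j\}\subseteq[m]$, take a fresh set $Q_{ij}$ of size $2a$. Let $Z_i\coloneqq Y_i\cup\bigcup_{j\ne i}Q_{ij}$ and $r\coloneqq y/m+(m-1)a$.

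For every $Y'$, we can partition $Y'\cup\bigcup Q_{ij}$ into sets $Z_i'\subseteq Z_i$ of size $r$. Indeed, let $y_i\coloneqq|Y'\cap Y_i|$. The flow sending $(y_i-y_j)/m$ from $i$ to $j$ has integer net outflow $y_i-y/m$ at $i$, and sends at most $a$ between any pair. So an integer flow with these properties exists. Give $a$ vertices of $Q_{ij}$ to each of $i$ and $j$, and then move vertices according to this flow.

Apply Lemma~\ref{lem:match} twice to each $Z_i$ and $r$, obtaining $(A_i^-,B_i^-)$ and $(A_i^+,B_i^+)$. Let each vertex of $B_i^-\cup B_i^+$ claim a neighbour. The \emph{entrances} of stage $i$ are $A_i^-$ and the vertices just claimed by $B_i^+$. Its \emph{exits} are $A_i^+$ and the vertices just claimed by $B_i^-$. The two matchings for $Z_i'$ give disjoint paths of length two from all the entrances to all the exits, whose middle vertices form $B_i^-\cup Z_i'\cup B_i^+$. Add fresh paths of length two so that all stages have the same number $O(\tau|Y|/m)$ of entrances.

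Give the entrances of stage $i$ the \emph{time} $(i-1)(t+2)$, and its exits that time plus two. Link the exits of each stage to the entrances of the next by paths of length $t$. From each unlinked exit grow a path ending at time $\ell_1$, and from each unlinked entrance grow a path back to time $0$. Only $O(mn_0)$ non-trivial paths are grown in this way. Let $S^-$ and $S^+$ consist of the vertices at times $0$ and $\ell_1$. Let $B$ consist of all the fresh and built vertices in the stages and on these paths.
\end{proof}

Call a rooted tree a \emph{part} if it has maximum degree at most $\Delta$, between $n/\tau^5$ and $O(n/\tau^5)$ vertices, and $O(\tau^5)$ \emph{marked} vertices, including the root. We now describe how a part with few leaves is cut up.

A \emph{letter} is a rooted tree with at most $\Lambda$ vertices and maximum degree at most $\Delta$, consisting of a downward path of length $t$ from the root, with subtrees hanging from vertices other than the root. Its \emph{size} is the number of vertices off the path, and its \emph{weight} is the number of leaves off the path. The letter of weight $0$ is \emph{bare}. Joining the letters of a word end to end gives a rooted tree.

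A letter of weight $b\ge1$ arises by adding $b$ paths in turn, so there are at most $\Lambda^{2b}$ such letters. Give each of them probability $\Lambda^{-4b}$, and give the bare letter the remaining probability, which exceeds $1/2$. The mean size of a letter is then at most $2/\Lambda$. Moreover, every word $u$ of total weight at most $|u|/\tau^2$ is plain.

Let $L_0\coloneqq2\tau$, and $L_j\coloneqq2^j\tau$ for $j\ge1$. We need the following kinds of rooted subtrees.
\begin{itemize}
\item A \emph{zone} is the tree of a word $u_0u_1\cdots u_{i-1}$ with $i\ge1$, where $|u_j|=L_j$, the word $u_0$ is bare, and $u_j$ has weight at most $L_j/\tau^2$.
\item A \emph{unit} is a path of length $g$, with nothing hanging from it, followed by a zone.
\item A \emph{clump} is a tree with at most $\Lambda$ vertices which is an edge-disjoint union of units, each unit except the first being rooted at a leaf of an earlier one.
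\item A \emph{connector} is a downward path of length $\ell_2$, together with everything that hangs from its vertices other than the last. We require that nothing hangs from the first $\ell_0+1$ vertices, and that fewer than $\log^3n$ vertices hang from each vertex other than the last.
\end{itemize}

\begin{lemma}\label{lem:cut}
Every part $T$ with $O(n/\tau^{33})$ leaves contains a family of clumps with the following properties.
\begin{enumerate}[label=(\roman*)]
\item A clump with root $v$ either equals $T_v$, or is obtained from $T_v$ by deleting the proper descendants of one vertex, at which a connector starts.
\item The clumps, each taken with its connector, are pairwise disjoint and contain no marked vertex. There are $O(n/\Lambda)$ connectors.
\item The clumps contain $\Omega(n/\tau^{14})$ units. In each clump, the zones have at most $4\ell_0$ vertices on average.
\end{enumerate}
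\end{lemma}

\begin{proof}
Let $M\coloneqq|T|$. We first find disjoint subtrees of at most $\Lambda$ vertices, called \emph{windows}, which have the form described in~(i) and cover at least $M/6$ vertices.

Call $v$ \emph{big} if $|T_v|>\Lambda$. If at most $M/2$ vertices are big, take the maximal trees $T_v$ with $v$ not big. Otherwise, the big vertices form a subtree with at most $M/\Lambda$ leaves. Deleting the leaves and the branching vertices of this subtree leaves at most $2M/\Lambda$ downward paths. In them we find disjoint paths on $\Lambda/100$ vertices which cover at least $2M/5$ vertices. The \emph{body} of such a path consists of the path and the subtrees attached to it at children which are not big. The bodies are disjoint. So the paths whose bodies have at most $\Lambda$ vertices and at most $\Lambda/\tau^{20}$ leaves of $T$ cover at least $M/3$ vertices.

Among the first three quarters of such a path, the number of vertices at which no connector along the path starts is
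\[
O(\ell_0\Lambda/\tau^{20})+O(\ell_2\Lambda/\log^3n)=o(\Lambda).
\]
So we can choose a connector starting in the third quarter. The window is the portion of the body down to its starting vertex. In both cases, discard the $O(\tau^5)$ windows which, together with their connectors, contain a marked vertex. The windows have $O(n/\tau^{33})$ leaves in total.

Now fix a window. Call a downward path to a leaf \emph{clear} if it has length at least $g+\ell_0$ and, for every $x\ge0$, at most $x/(4g)$ leaves hang from its first $x+1$ vertices. While possible, take a deepest vertex $v$ at which a clear path starts in the current tree. Record the current subtree at $v$, and delete the proper descendants of $v$. We call what finally remains the \emph{stump}.

Each recorded tree is a unit. If it has one leaf, then it is a path of length exactly $g+\ell_0$, and we call it \emph{trivial}. Otherwise its clear path has length $g+\ell$ for some $\ell\ge3g$. Let $i$ be maximal with $2^i\tau t\le\ell$. Read the $2^i\tau t$ edges which follow the first $g$ as a word $u_0\cdots u_{i-1}$, whose last letter includes everything below. By clearness, $u_0$ is bare, and for $1\le j\le i$ the first $2^j\tau$ letters have weight $O(2^j\tau t/g)$. This gives the required bounds on the weights.

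Next, let $u$ be a vertex of the stump, or a vertex of a unit other than its root, and suppose that this tree has $b$ leaves below or at $u$. Every downward path from $u$ in this tree has length at most $4gb$. Indeed, extend the path to a leaf. No final portion of it is clear. So, while its length is at least $g+\ell_0$, we can remove an initial portion having at most $4g$ vertices per hanging leaf. There are $b-1$ hanging leaves in all.

Decompose a unit or stump with $b$ leaves into paths, by always following a child with the most leaves below it. Each leaf lies below the starts of at most $1+\log_2b\le\tau$ paths. So the tree has $O(g\tau b)$ vertices. Cutting off a unit with $b$ leaves reduces the number of leaves by $b-1$. Hence the stumps and the non-trivial units have $O(g\tau\cdot n/\tau^{33})=O(n/\tau^{23})$ vertices in total. It follows that there are $\Omega(M/g)=\Omega(n/\tau^{14})$ units, and that their zones have at most $2\ell_0$ vertices on average.

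Each unit rooted in a stump forms a clump together with all units below it in its window. Keep the clumps whose zones have at most $4\ell_0$ vertices on average; these contain at least half of the units. Keep the connectors which start in these clumps.
\end{proof}

The following lemma is the heart of the proof.

\begin{lemma}\label{lem:route}
Let $T$ be a part with $O(n/\tau^{33})$ leaves whose root has been placed. Let $S^-,S^+$ be disjoint sets of size $w\le n/\tau^{15}$ which avoid the image of the root. We can build disjoint sets $F$ and $R$ with
\[
|R|\le O(\tau^6w)+n/\Lambda^{1/3},
\]
and fix images in $F$ for the marked vertices, so that the following holds. Given any $w$ disjoint paths of length $\ell_1$ from $S^-$ to $S^+$ which avoid $F\cup R$, there is an embedding of $T$ which extends the fixed images, covers $F$ and these paths, and otherwise uses only vertices of $R$.
\end{lemma}

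\begin{proof}
We call the given paths \emph{segments}. Steps 1--3 do not depend on them. Let
\[
w'\coloneqq w+n/\Lambda,\qquad m_1\coloneqq\Lambda^2n_0,\qquad m_2\coloneqq2^{-\tau/3}n.
\]

\emph{Step 1: the fixed part.}
Apply Lemma~\ref{lem:cut}. Choose \emph{main} clumps containing between $w-\Lambda$ and $w$ units in total, and $m_2$ further \emph{spare} clumps. Build a concentrator of capacity $m_1$ for $S^-$.

Delete from $T$ the chosen clumps, except for their roots, and their connectors, except for the last vertices. For each of these connectors, join its last vertex to the root of its clump by an auxiliary edge. This gives a tree of maximum degree at most $\Delta$ which contains all marked vertices. Embed it by Lemma~\ref{lem:cover}, so that each of the $O(m_1)$ hubs is the image of the root of a spare clump. Let $F$ be its image.

\emph{Step 2: the tracks.}
For $0\le i\le\log_2\Lambda$, build a track $\mathcal K_i$ of width $N_i\coloneqq2^{-i}\tau^3w'$. It has a \emph{first section} of length $L_{i-1}$ and a \emph{second section} of length $L_i$, where $L_{-1}\coloneqq0$. We apply Lemma~\ref{lem:plant} to each track, with these two lengths as $L^-$ and $L^+$ and with the following indices.
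\begin{itemize}
\item In $\mathcal K_0$ there are $\lfloor\eta N_0\rfloor$ indices with bare words, called \emph{inputs}.
\item Each zone $u_0\cdots u_{i-1}$ of a main clump gives one index in $\mathcal K_j$ for every $j\in[i]$. For $j<i$, this index has word $u_{j-1}u_j$ and \emph{type} $(u_{j-1},u_j)$. For $j=i$, its word is $u_{i-1}$ followed by bare letters, and its type is $(u_{i-1},\mathsf{end})$.
\item In $\mathcal K_1$ there are $w$ further indices with bare words, of type $(u_0,\mathsf{seg})$, where $u_0$ is bare.
\end{itemize}
The zones of the main clumps have at most $4\ell_0w$ vertices. So for $j\ge1$ the track $\mathcal K_j$ has $O(2^{-j}w)\le\eta N_j$ indices. In each track, at most $n_0$ indices are not live. We call the vertex $x_j$ of Lemma~\ref{lem:plant} the \emph{junction} of its index. Along the path representing each edge of a track, grow a private copy of the hanging subtrees of its label. These subtrees have $O(\tau^2w')$ vertices in total.

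Number the layers of the second section of $\mathcal K_i$, and those of the first section of $\mathcal K_{i+1}$, by $0,\dots,L_i$. For each multiple $j$ of $3$ with $0\le j\le L_i-3$, each $a\in\{j,j+1\}$ and each $b\in\{j+2,j+3\}$, apply Lemma~\ref{lem:virtual} with $\ell=(b-a)t$ to layer $a$ of the former and layer $b$ of the latter. We call the resulting paths \emph{bridges}. The tracks and bridges have $O(\tau^6w')$ vertices in total.

The \emph{ports} are the vertices of $S^+$, the images of the roots of the chosen clumps, the vertices of the hanging subtrees, and the junctions outside $\mathcal K_0$. There are $O(\tau^2w')$ ports, which is fewer than the number of live inputs. Using paths of length $t$, link the ports to the junctions of live inputs, and link the junctions of type $(u_0,\mathsf{seg})$ to $S^-$.

\emph{Step 3: structures for repairs.}
Build a second concentrator, of capacity $2m_2$, for the ports. Grow a copy of $U_\Lambda$ from each of its hubs. These copies have at most $n/\Lambda$ vertices in total.

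Build a third concentrator for the ports and the vertices of these copies. Its capacity is $O(n/\Lambda)$ and at least the number of connectors. Build a subdivided Bene\v s network of width $O(n/\Lambda)$, whose first layer contains its hubs and whose edges are paths of length $\lceil4\log n\rceil$. Join distinct vertices of the last layer to the images of the last vertices of the chosen connectors. We choose the length of these paths so that a route from a hub through the network to such an image has length $\ell_2-\ell_0$. Finally, grow a copy of $U_{\log^3n}$ from each vertex outside $F$ of the network and of these paths. All of this uses $O(\tau^4w')+n\Lambda^{-1+o(1)}$ vertices.

Let $R$ consist of all vertices outside $F$ built so far in this proof. It has the stated size. From now on the segments are given.

\emph{Step 4: embedding the main clumps.}
We maintain a consistent assignment in each track, starting with the empty one and never removing anything from it. Suppose that we stand at the junction of a live index $j$ of $\mathcal K_i$, whose word ends in $u$ with $|u|=L_i$, and that we want to reach an index of $\mathcal K_{i+1}$ of type $(u,u')$. A \emph{crossing} consists of
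\begin{itemize}
\item a live index $j'$ of this type which has not been visited;
\item consistent extensions of the two assignments to the halves $(j,+)$ and $(j',-)$;
\item a bridge from a vertex of the first path, in layer $a$, to a vertex of the second, in layer $b$, such that letters $a+1,\dots,b$ of $u$ are bare.
\end{itemize}
If a crossing exists, we make the two extensions. The first path up to the bridge, the bridge, and the rest of the second path, together with their hanging subtrees, form a copy of the tree of $u$ ending at the junction of $j'$. By Lemma~\ref{lem:plant}(ii), copies obtained from different crossings meet only at the junction of a common index.

We treat the units of the main clumps from the top down. The root of the current unit lies on a port. Follow its link to an input, cross to an index of type $(u_0,\mathsf{seg})$, and follow the link to $S^-$. Then follow the segment to $S^+$ and the link to another input. This is a path of length $3t+\ell_0+\ell_1=g$. Embed the zone $u_0\cdots u_{i-1}$ by crossing in turn to indices of types $(u_0,u_1),\dots,(u_{i-1},\mathsf{end})$. The leaves of the unit then lie on ports.

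If a required link or crossing does not exist, the unit \emph{fails}. In this case we leave it unembedded apart from its root, and skip all units below it in its clump. The indices it visited still count as visited.

We claim that $O(\tau n_0)$ units fail. Each port and each index is visited at most once, so missing links cause at most $2n_0$ failures. Now fix $i$ and a type $(u,u')$ in $\mathcal K_{i+1}$, and write $L\coloneqq L_i$. Suppose that $f$ attempts to reach this type fail, and that $f_0$ indices of this type are not live. There are at least as many indices of this type as attempts. So at least $f-f_0$ live ones are never visited.

Suppose that $f-f_0>100^{-L}N_i$, and consider the final assignments. Let $\cP^+$ be the set of all paths which can be consistently assigned to a half $(j,+)$ at which one of these attempts failed. Let $\cP^-$ be the corresponding set for the halves $(j',-)$ of unvisited live indices of this type. Both tracks have length at most $3L$, so Lemma~\ref{lem:plant}(iii) gives
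\[
|\cP^\pm|\ge100^{-L}N_i\cdot D^LC_1^{-3L}=N_i(D/C_2)^L.
\]
By Lemma~\ref{lem:thin}, each family has fewer than $L/20$ thin steps in its section. At most $L/\tau^2$ letters of $u$ are not bare. So for some multiple $r$ of $3$, letters $r+1,r+2,r+3$ are bare, step $r+1$ is not thin for $\cP^+$, and step $r+3$ is not thin for $\cP^-$. Thus some layer $a\in\{r,r+1\}$ is wide for $\cP^+$, and some layer $b\in\{r+2,r+3\}$ is wide for $\cP^-$. By Lemma~\ref{lem:virtual}, a bridge joins the two sets of visited vertices. This gives a crossing for one of the failed attempts. As consistency is preserved by restriction, this crossing also existed when the attempt was made, a contradiction.

Since the words are plain, there are at most $3\cdot27^L$ types in $\mathcal K_{i+1}$. So at most $n_0+3(27/100)^LN_i\le2n_0$ attempts to enter $\mathcal K_{i+1}$ fail. Summing over $i$ proves the claim.

\emph{Step 5: repairs.}
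Each embedded unit covers one segment. So at most $\Lambda+O(\Lambda\tau n_0)\le m_1$ segments are uncovered. Join their starting vertices to distinct hubs of the first concentrator. Each of these hubs carries the root of a spare clump. Embed the first $\ell_0+\ell_1$ edges of this clump along the concentrator path and the segment, ending at a port.

What remains of the chosen clumps is a collection of at most $2m_2$ trees, one for each spare clump and each failed unit. They have at most $\Lambda$ vertices each, and their roots lie on distinct ports. Each begins with a path of length $\ell_0$ from which nothing hangs, because $g+\ell_0\ge\ell_1+2\ell_0$. Embed these paths in the second concentrator, and the rest of the trees in the copies of $U_\Lambda$.

Only the connectors remain. Their first vertices lie on distinct vertices, each a port or in a copy of $U_\Lambda$. Route their paths through the third concentrator, and then through the Bene\v s network to their prescribed ends. Embed the hanging subtrees in the copies of $U_{\log^3n}$.
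\end{proof}

The iteration ends with one of the following two absorbers.

\begin{lemma}\label{lem:last}
Let $T$ be a part whose root has been placed outside a set $Y$, and let $0\le y\le|Y|$. Suppose that
\begin{enumerate}[label=(\alph*)]
\item $|Y|\le3n/\tau^{90}$ and $T$ has at least $n/\tau^{38}$ leaves, or
\item $|Y|\le n/\log^{100}n$.
\end{enumerate}
Then we can build a set $F$, and fix images in $F$ for the marked vertices, so that for every $Y'\subseteq Y$ of size $y$ these images extend to an embedding of $T$ onto $F\cup Y'$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:match} to $Y$ and $y$, obtaining $A$, $B$ and a bipartite graph $H$.

Suppose first that~(a) holds, or that~(b) holds and $T$ has at least $n/\log^{40}n$ leaves. Choose a maximal set of unmarked leaves with distinct parents, and let $Q$ be the set of these parents. Then $|Q|\ge\tau\sqrt{n|A|}$. By Lemma~\ref{lem:cover}, we can embed $T$ without the chosen leaves so that $A$ is covered by $Q$. Embed by claims the chosen leaves whose parents are not on $A$. For each $Y'$, a perfect matching between $A$ and $B\cup Y'$ embeds the others.

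In the remaining case, $T$ has $O(n/\log^{40}n)$ vertices which are marked or do not have degree two. So it contains disjoint paths $P_a$, for $a\in A$, of length $\ell\coloneqq\lceil\log^5n\rceil$ which avoid all these vertices. Embed the forest obtained by deleting their interiors.

We use a standard gadget (see~\cite{KO,Mon}). Given $v\in B\cup Y$, claim two neighbours $c_0,c_1$ of $v$. Join them by a path $c_1c_2\cdots c_{2k}$, where $c_{2k}=c_0$ and $k\coloneqq\lceil3\log n\rceil$. For $0<i<k$, join $c_i$ to $c_{2k-i}$ by a path of length $\lceil4\log n\rceil$. Starting with either $c_0c_{2k-1}$ or $c_0vc_1$, alternate between these paths and edges $c_ic_{i+1}$ towards $c_k$. This gives two paths from $c_0$ to $c_k$ whose vertex sets differ exactly in $v$.

For each edge $av$ of $H$ with $a\in A$, build a separate gadget for $v$. For each $a$, join its $O(\sqrt\tau)$ gadgets, taken without the vertices $v$, into a path of length $\ell-1$ between the images of the ends of $P_a$. Given $Y'$, take a perfect matching of $H$ between $A$ and $B\cup Y'$, and let the path of $a$ absorb the partner of $a$. Here $A$ serves only as an index set, and we do not include it in $F$.
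\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $T\in\cT(n,\Delta)$. Partition $T$ into subtrees $T^1,\dots,T^s$ with between $n/\tau^5$ and $O(n/\tau^5)$ vertices each. Number them so that $T^1$ contains the most leaves of $T$ and each later one is adjacent to an earlier one. Root $T$ at an internal vertex of $T^1$. Mark the root and the ends of all edges between different subtrees. Then each $T^j$ is a part.

Let $Y_0\coloneqq W_2\cup W_2'$ and $y_0\coloneqq|Y_0|-\lfloor h_2/4\rfloor$, where $h_2$ is the capacity of this reservoir. We treat $T^1,T^2,\dots$ in turn, building in $(W_1,W_1')$. The root of $T^1$ is placed on a fresh vertex. The root of each later part is placed by a claim from the image of its parent, which is marked.

If $T$ has at least $n/\tau^{33}$ leaves, then $T^1$ has at least $n/\tau^{38}$, and we put $J\coloneqq1$. Otherwise every part has $O(n/\tau^{33})$ leaves. In this case, as long as $|Y_{j-1}|>n/\log^{100}n$, we apply Lemma~\ref{lem:segments} to $Y_{j-1}$ and $y_{j-1}$, obtaining $B_j,S^-,S^+$. We then apply Lemma~\ref{lem:route} to $T^j$, obtaining sets $F_j$ and $Y_j\coloneqq R$. Note that
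\[
|Y_j|\le O(|Y_{j-1}|/\tau)+n/\Lambda^{1/3}\le|Y_{j-1}|/2.
\]
For every $Y'\subseteq Y_{j-1}$ of size $y_{j-1}$, there is an embedding of $T^j$ which covers $B_j\cup F_j\cup Y'$ and otherwise lies in $Y_j$. The number $y_j$ of vertices of $Y_j$ which it leaves uncovered does not depend on $Y'$. Let $J$ be the first index with $|Y_{J-1}|\le n/\log^{100}n$, so that $J=O(\log\log n)$.

In both cases, apply Lemma~\ref{lem:last} to $T^J$, $Y_{J-1}$ and $y_{J-1}$, obtaining $F_J$. We have built $O(n/\tau^4)$ vertices in total. Each vertex took part in $O(1)$ constructions, each of which left it with $O(\sqrt\tau)$ claims. So our standing assumptions on the reservoir hold.

Let $V^*\coloneqq F_J\cup\bigcup_{1\le j<J}(B_j\cup F_j\cup Y_j)$, and let $T^*$ be the subtree of $T$ spanned by $T^1,\dots,T^J$. By using the rounds in order, we see that for every $Y'\subseteq Y_0$ of size $y_0$ there is an embedding of $T^*$ onto $V^*\cup Y'$. The images of the marked vertices do not depend on $Y'$.

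Let $U\coloneqq V(G)\setminus(V^*\cup Y_0)$, so that $V_0\subseteq U$. The forest $T-T^*$ has $n-|V^*|-y_0=|U|+\lfloor h_2/4\rfloor$ vertices. Each of its components is a union of parts and is attached to a marked vertex of $T^*$. Embed this forest by Lemma~\ref{lem:finish}. This covers $U$ and leaves uncovered a set $Y'\subseteq Y_0$ of size exactly $y_0$. Embedding $T^*$ onto $V^*\cup Y'$ completes a copy of $T$.
\end{proof}

\section{Random and pseudorandom graphs}\label{sec:app}

Condition~\ref{G3} is inherited by spanning subgraphs, so it suffices to check it before any edges are deleted. We may assume that $\eps<1/10$.

\begin{proof}[Proof of Theorem~\ref{thm:gnp}]
Let $d\coloneqq np$. By standard binomial tail bounds, there is $c=c(\eps)>0$ such that a.a.s.~all degrees of $G_{n,p}$ lie between $cd$ and $4d$, and all but $n^{1-c}$ of them are at least $(1-\eps/2)d$. Moreover, a.a.s.~the adjacency matrix differs from its expectation by $O(\sqrt d)$ in operator norm~\cite[Theorem~5.2]{LR}. Since $d\ge\log n$, this gives~\ref{G3}.

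After deleting at most a $(1/2-\eps)$-fraction of the edges at each vertex, all degrees are at least $cd/2$, and all but $n^{1-c}$ are at least $(1/2+\eps/2)d$. So Theorem~\ref{thm:main} applies with $\min\{\eps,c\}/2$ in place of $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
If $d/\lambda\ge(\log\log n)^{10^5}$, then an $(n,d,\lambda)$-graph satisfies~\ref{G3} by the expander mixing lemma. After the deletion, \ref{G1} and~\ref{G2} clearly hold. This proves~(i).

For $3\le d\le n/2$, the graph $G_{n,d}$ is a.a.s.~an $(n,d,O(\sqrt d))$-graph~\cite{CGJ,TY}. The same follows for $d>n/2$ by taking complements. So~(ii) holds with $C=3\cdot10^5$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABET} P.~Allen, J.~B\"ottcher, J.~Ehrenm\"uller and A.~Taraz, The bandwidth theorem in sparse graphs, \emph{Adv. Comb.} (2020), Paper No.~6.

\bibitem{ABKN} P.~Allen, J.~B\"ottcher, Y.~Kohayakawa and M.~Neve, Local resilience for containment of bounded degree spanning subgraphs, arXiv:2609.14834.

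\bibitem{AKS} N.~Alon, M.~Krivelevich and B.~Sudakov, Embedding nearly-spanning bounded degree trees, \emph{Combinatorica} \textbf{27} (2007), 629--644.

\bibitem{BCS} J.~Balogh, B.~Csaba and W.~Samotij, Local resilience of almost spanning trees in random graphs, \emph{Random Structures Algorithms} \textbf{38} (2011), 121--139.

\bibitem{BKS} S.~Ben-Shimon, M.~Krivelevich and B.~Sudakov, Local resilience and Hamiltonicity Maker--Breaker games in random regular graphs, \emph{Combin. Probab. Comput.} \textbf{20} (2011), 173--211.

\bibitem{Bla} D.~Blackwell, An analog of the minimax theorem for vector payoffs, \emph{Pacific J. Math.} \textbf{6} (1956), 1--8.

\bibitem{CLZ} A.~Cohen Antonir, L.~Lichev and M.~Zhukovskii, Universality in random graphs via optimal linking systems: trees and beyond, arXiv:2608.06358.

\bibitem{CEGKO} P.~Condon, A.~Espuny D\'iaz, A.~Gir\~ao, D.~K\"uhn and D.~Osthus, Dirac's theorem for random regular graphs, \emph{Combin. Probab. Comput.} \textbf{30} (2021), 17--36.

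\bibitem{CGJ} N.~Cook, L.~Goldstein and T.~Johnson, Size biased couplings and the spectral gap for random regular graphs, \emph{Ann. Probab.} \textbf{46} (2018), 72--125.

\bibitem{DS} A.~Daniely and S.~Shalev-Shwartz, Optimal learners for multiclass problems, \emph{Proc. COLT} (2014), 287--316.

\bibitem{DKLMPS} N.~Dragani\'c, J.~Kim, H.~Lee, D.~Munh\'a Correia, M.~Pavez-Sign\'e and B.~Sudakov, Hamilton cycles in pseudorandom graphs: resilience and approximate decompositions, arXiv:2507.22807.

\bibitem{DKN} N.~Dragani\'c, M.~Krivelevich and R.~Nenadov, Rolling backwards can move you forward: on embedding problems in sparse expanders, \emph{Trans. Amer. Math. Soc.} \textbf{375} (2022), 5195--5216.

\bibitem{FFP} P.~Feldman, J.~Friedman and N.~Pippenger, Wide-sense nonblocking networks, \emph{SIAM J. Discrete Math.} \textbf{1} (1988), 158--173.

\bibitem{FP} J.~Friedman and N.~Pippenger, Expanding graphs contain all small trees, \emph{Combinatorica} \textbf{7} (1987), 71--76.

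\bibitem{HMMS} S.~Hanneke, Q.~Meng, S.~Moran and A.~Shaeiri, An optimal Sauer lemma over $k$-ary alphabets, preprint (2026).

\bibitem{HMMP} J.~Hyde, N.~Morrison, A.~M\"uyesser and M.~Pavez-Sign\'e, Spanning trees in pseudorandom graphs via sorting networks, arXiv:2311.03185.

\bibitem{KKO} F.~Knox, D.~K\"uhn and D.~Osthus, Edge-disjoint Hamilton cycles in random graphs, \emph{Random Structures Algorithms} \textbf{46} (2015), 397--445.

\bibitem{KSS} J.~Koml\'os, G.~N.~S\'ark\"ozy and E.~Szemer\'edi, Proof of a packing conjecture of Bollob\'as, \emph{Combin. Probab. Comput.} \textbf{4} (1995), 241--255.

\bibitem{KO} D.~K\"uhn and D.~Osthus, On P\'osa's conjecture for random graphs, \emph{SIAM J. Discrete Math.} \textbf{26} (2012), 1440--1457.

\bibitem{LS} C.~Lee and B.~Sudakov, Dirac's theorem for random graphs, \emph{Random Structures Algorithms} \textbf{41} (2012), 293--305.

\bibitem{LR} J.~Lei and A.~Rinaldo, Consistency of spectral clustering in stochastic block models, \emph{Ann. Statist.} \textbf{43} (2015), 215--237.

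\bibitem{Lei} F.~T.~Leighton, \emph{Introduction to Parallel Algorithms and Architectures: Arrays, Trees, Hypercubes}, Morgan Kaufmann, 1992.

\bibitem{Mon} R.~Montgomery, Spanning trees in random graphs, \emph{Adv. Math.} \textbf{356} (2019), 106793.

\bibitem{Mon2} R.~Montgomery, Hamiltonicity in random graphs is born resilient, \emph{J. Combin. Theory Ser. B} \textbf{139} (2019), 316--341.

\bibitem{NST} R.~Nenadov, A.~Steger and M.~Truji\'c, Resilience of perfect matchings and Hamiltonicity in random graph processes, \emph{Random Structures Algorithms} \textbf{54} (2019), 797--819.

\bibitem{Pab} C.~Pabbaraju, The optimal sample complexity of multiclass and list learning, preprint (2026).

\bibitem{SV} B.~Sudakov and V.~H.~Vu, Local resilience of graphs, \emph{Random Structures Algorithms} \textbf{33} (2008), 409--433.

\bibitem{TY} K.~Tikhomirov and P.~Youssef, The spectral gap of dense random regular graphs, \emph{Ann. Probab.} \textbf{47} (2019), 362--419.

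\end{thebibliography}

\end{document}
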